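\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[vmargin=1in,hmargin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\renewcommand{\H}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lb}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\db}{\bar\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hyp}{\mathrm{hyp}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
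\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Algebraically primitive Veech fibrations with hyperelliptic fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an algebraically primitive Veech surface which is hyperelliptic and has a zero of order at least three is, up to the action of $\GL^+(2,\R)$, one of Veech's regular polygon surfaces. The same argument classifies the algebraically primitive Teichm\"uller curves in both hyperelliptic components of strata, in every genus $g\ge3$. The main tool is a conservation law, valid in all strata, for the moments of the Galois conjugate eigenforms along a Teichm\"uller curve.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main problem and results}
This paper is about which Veech surfaces exist, and hence which complex surfaces can be built from them. A translation surface $(X,\omega)$ of genus $g$ is a \emph{Veech surface} if the derivatives of its affine automorphisms form a lattice $\SL(X,\omega)\subset\SL(2,\R)$. Its orbit then projects to an algebraic curve in $\M_g$, called a \emph{Teichm\"uller curve}. Over a suitable finite cover of this curve, the surfaces in the orbit fit into a semistable family, which Freedman and Lucas \cite{FL} call a \emph{Veech fibration}.

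The traces of $\SL(X,\omega)$ generate a number field of degree at most $g$. When the degree is $g$, the surface is \emph{algebraically primitive}. Freedman and Lucas computed the invariants of congruence Veech fibrations for the algebraically primitive surfaces known today. These are McMullen's examples in genus two, some of Veech's regular polygon surfaces, and two sporadic surfaces $E_7$ and $E_8$. It is not known whether there are others.

\begin{problem}\label{prob}
Classify the algebraically primitive Teichm\"uller curves of genus $g\ge 3$.
\end{problem}

There are finitely many in each genus \cite{EFW}, but the proof does not produce a list. The problem splits in two, according to whether or not $-I\in\SL(X,\omega)$. For an algebraically primitive surface this happens exactly when $X$ is hyperelliptic (Remark~\ref{rem:minusI}). The regular polygons are on the hyperelliptic side, while $E_7$ and $E_8$ are not. We solve the hyperelliptic half of Problem~\ref{prob} in all genera, except when every zero of $\omega$ has the smallest possible order.

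Let $(Y_n,\omega_n)$ be the regular $n$-gon with opposite sides identified if $n$ is even, and the double regular $n$-gon if $n$ is odd \cite{Veech}.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be an algebraically primitive Veech surface with $X$ hyperelliptic. Suppose that $\omega$ has a zero of order at least $3$, or a double zero that is not a Weierstrass point. Then $(X,\omega)$ lies in the $\GL^+(2,\R)$-orbit of $(Y_n,\omega_n)$, where $n$ is a prime, twice a prime, or a power of $2$.
\end{theorem}

In particular, the Veech fibrations with such fibers are those of the regular polygons, studied in \cite[\S6.6]{FL}. The hypothesis on the zeros always holds in the hyperelliptic components of strata when $g\ge3$, so there the classification is complete.

\begin{corollary}\label{cor:components}
Let $g\ge3$.
\begin{enumerate}[label=(\roman*)]
\item The algebraically primitive Teichm\"uller curves in $\Omega\M_g(2g-2)^{\hyp}$ are those generated by $Y_{2g+1}$, if $2g+1$ is prime, and by $Y_{4g}$, if $g$ is a power of $2$.
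\item The only algebraically primitive Teichm\"uller curve in $\Omega\M_g(g-1,g-1)^{\hyp}$ is the one generated by $Y_{4g+2}$ if $2g+1$ is prime. Otherwise there is none.
\end{enumerate}
\end{corollary}

The component in (ii) was recently classified by Lee \cite{Lee}; see \S\ref{subsec:previous}. Beyond these two components, Theorem~\ref{thm:main} says that there are no algebraically primitive Teichm\"uller curves in any other hyperelliptic locus that satisfies its hypothesis.

In each genus, the theorem leaves out the $g$ hyperelliptic loci in which every zero is either simple or a double zero at a Weierstrass point. In genus two these loci contain infinitely many algebraically primitive curves \cite{McM03}. We do not settle them for $g\ge3$.

\subsection{About the proofs}
Write $\omega=da+i\,db$, and parametrize the Teichm\"uller disk by the forms $\omega_\tau=da+\tau\,db$ with $\tau\in\H$. Each embedding $\sigma$ of the trace field gives an eigenform for real multiplication. Dividing it by $\omega_\tau$ gives a meromorphic function $f_\sigma$, which we scale so that $\int_X f_\sigma^2\,da\,db=1$. Let $\lambda_\sigma$ be the corresponding Lyapunov exponent. Our main technical result holds in every stratum, hyperelliptic or not.

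\begin{theorem}\label{thm:conservation}
Let $(X,\omega)$ be an algebraically primitive Veech surface of area one. If $\sum_{i=1}^k(1-\lambda_{\sigma_i})<2$, then
\[
\int_X f_{\sigma_1}\cdots f_{\sigma_k}\,da\,db
\]
converges and is independent of $\tau$.
\end{theorem}

To prove it, we apply the Picard--Fuchs operator of an eigenform to its abelian integral. This device goes back to Manin \cite{Manin}. The result is a single-valued function, which vanishes at the zeros of $\omega$ by M\"oller's torsion theorem. Theorem~\ref{thm:conservation} then follows by integrating by parts.

Under the hypothesis of Theorem~\ref{thm:main}, the second exponent exceeds $1/2$, so the moments of the corresponding function $f_\sigma$ are conserved up to order four. We show that $x=f_\sigma$ is a coordinate on the quotient sphere. A second integration by parts shows that its moments satisfy Pearson's equation, the equation that characterizes the classical orthogonal polynomials. It follows that, after a change of time, all the branch points move by one autonomous equation $(dx/dt)^2=\Delta_0(x)$, with $\Delta_0$ a polynomial of degree at most two. This equation can be solved explicitly. Comparing the solutions at the complex times when they collide forces the Chebyshev families
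\[
y^2=T_n(x)-s\qquad\text{or}\qquad y^2=(x\pm2)(T_n(x)-s),
\]
where $T_n(u+u^{-1})=u^n+u^{-n}$. These are the families of the regular polygons.

\subsection{Previous work}\label{subsec:previous}
McMullen classified the primitive Teichm\"uller curves in genus two \cite{McM03,McM05,McM06}; see \cite{McM23} for a survey. In higher genus, finiteness of algebraically primitive curves was proved by M\"oller \cite{Mol08} in $\Omega\M_g(g-1,g-1)^{\hyp}$, by Matheus--Wright \cite{MW} in the minimal strata of odd prime genus, by Bainbridge--Habegger--M\"oller \cite{BHM} in genus three, by Apisa \cite{Apisa} in the hyperelliptic components, and by Eskin--Filip--Wright \cite{EFW} in general.

Complete lists are rarer. Winsor \cite{Winsor} showed that the regular $14$-gon is the only example in $\Omega\M_3(2,2)^{\hyp}$, and Lee \cite{Lee} classified the examples in $\Omega\M_g(g-1,g-1)^{\hyp}$. These are the closest results to ours. Our proof does not use them, or any of the finiteness theorems.

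The comparison of Lyapunov exponents with orders of vanishing, which we use in \S\ref{subsec:exponents} and \S\ref{subsec:least}, is due to Chen--M\"oller \cite{CM} and Yu--Zuo \cite{YZ}. It was applied to algebraically primitive curves in \cite{BHM}. Real multiplication on the Chebyshev families was studied by Tautz--Top--Verberkmoes \cite{TTV}.

\subsection{Contents}
Section~\ref{sec:background} sets up the eigenfunctions $f_\sigma$ and bounds their poles. Section~\ref{sec:conservation} proves Theorem~\ref{thm:conservation} and Pearson's equation. Section~\ref{sec:sphere} passes to the quotient sphere and shows that one eigenfunction is a coordinate on it. Section~\ref{sec:motion} determines the motion of the branch points and proves Theorem~\ref{thm:main}.

\section{Background}\label{sec:background}

We fix notation for the Teichm\"uller disk in \S\ref{subsec:flat}, define the eigenfunctions in \S\ref{subsec:eigen}, and relate their poles to the Veech fibration in \S\ref{subsec:exponents}. Throughout the paper, $(X,\omega)$ is an algebraically primitive Veech surface of genus $g$ and area one, with trace field $K$ and zero set $\Sigma$.

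\subsection{Flat coordinates}\label{subsec:flat}
Write $\omega=da+i\,db$. The vector fields $\partial_a$ and $\partial_b$ are defined on all of $X\setminus\Sigma$. For $\tau\in\H$, the form $\omega_\tau=da+\tau\,db$ is holomorphic for a unique complex structure $X_\tau$. Put $z=a+\tau b$. The surfaces $X_\tau$ form a holomorphic family, with charts $(z,\tau)$ away from $\Sigma$. Near a zero of order $m$ we center $a$ and $b$ at the zero, and the chart is $(z^{1/(m+1)},\tau)$. Each point of $X$ traces out a holomorphic section of the family.

We regard functions on the family as functions on $X\times\H$. A dot denotes the derivative in $\tau$ \emph{with the point of $X$ held fixed}. Put $\db=\partial_b-\tau\partial_a$. If $h$ is holomorphic on the family, then
\begin{equation}\label{eq:dbar}
\db h=0\qquad\text{and}\qquad\db\dot h=h_a .
\end{equation}

\begin{definition}
Let $h$ be a meromorphic function, on one surface $X_\tau$ or on an open part of the family, with poles only along $\Sigma$. Its \emph{weight} is the least $w\ge0$ such that $h$ has a pole of order at most $w(m+1)$ at every zero of order $m$.
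\end{definition}

Thus $h=O(|z|^{-w})$ near $\Sigma$, and $h\omega_\tau$ is holomorphic exactly when $w<1$. All such estimates are locally uniform in $\tau$. By Cauchy's estimates, $\dot h$ and $\ddot h$ are also $O(|z|^{-w})$, while $h_a$ and $h_b$ are $O(|z|^{-w-1})$.

We write
\[
\la h\ra=\int_X h\,da\,db .
\]
For $w<2$ this converges and may be differentiated under the integral sign. If $k$ is smooth on $X\setminus\Sigma$, with $k=O(|z|^{-s})$ and $dk=O(|z|^{-s-1})$ for some $s<1$, then Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\la k_a\ra=\la\db k\ra=0 .
\end{equation}

\subsection{Eigenfunctions}\label{subsec:eigen}
We rely on two theorems of M\"oller.

\begin{theorem}[M\"oller \cite{Mol06a,Mol06b}]\label{thm:moller}
Let $W_{\id}\subset H^1(X;\R)$ be the span of $[da]$ and $[db]$, and let $W_\sigma$ be its Galois conjugate under an embedding $\sigma:K\to\R$.
\begin{enumerate}[label=(\roman*)]
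\item We have $H^1(X;\R)=\bigoplus_\sigma W_\sigma$. The summands are orthogonal for the intersection form, and each is a sub-Hodge structure of $H^1(X_\tau)$ for every $\tau$.
\item For every $\tau$, the difference of any two zeros of $\omega_\tau$ is torsion in the Jacobian of $X_\tau$.
\end{enumerate}
\end{theorem}

After rotating $\omega$, we may assume that the horizontal direction is periodic. A horizontal affine multitwist acts on $\H$ by a translation $\tau\mapsto\tau+\ell$ with $\ell>0$, and on each $W_\sigma$ by a nontrivial unipotent map. Choose a basis $\alpha_\sigma,\beta_\sigma$ of $W_\sigma$ such that $\alpha_\sigma\cup\beta_\sigma=1$ and the multitwist fixes $\beta_\sigma$. For $\sigma=\id$, take $[da],[db]$.

There is a holomorphic map $\phi_\sigma:\H\to\H$ such that $\alpha_\sigma+\phi_\sigma(\tau)\beta_\sigma$ is the class of a holomorphic form $\omega_\sigma$ on $X_\tau$. It is equivariant for the actions of the affine group on $W_{\id}$ and $W_\sigma$. In particular $\phi_\sigma(\tau+\ell)-\phi_\sigma(\tau)$ is a nonzero real constant. Since $\phi_\sigma$ maps $\H$ to $\H$, it follows that
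\begin{equation}\label{eq:cusp}
\phi_\sigma(\tau)=\kappa_\sigma\tau+k_\sigma\bigl(\exp(2\pi i\tau/\ell)\bigr),
\end{equation}
with $\kappa_\sigma>0$ and $k_\sigma$ holomorphic on the unit disk. So no $\phi'_\sigma$ vanishes on some half-plane $U=\{\Im\tau>\text{const}\}$. We work over $U$ from now on.

\begin{definition}
The \emph{eigenfunction} attached to $\sigma$ is
\[
f_\sigma=\frac{\omega_\sigma}{\sqrt{\phi_\sigma'}\;\omega_\tau},
\]
with $f_{\id}=1$. We let $\epsilon_\sigma<1$ be its weight, and let $p_\sigma(\tau)$ be half the Schwarzian derivative of $\phi_\sigma$.
\end{definition}

The conclusion of Theorem~\ref{thm:conservation} concerns these functions. It extends from $U$ to the rest of the disk by analytic continuation, with the sign ambiguity of the square roots.

\begin{lemma}\label{lem:eigen}
The eigenfunctions have the following properties.
\begin{enumerate}[label=(\roman*)]
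\item For each $\tau\in U$, they form a basis of the functions of weight less than $1$ on $X_\tau$, and $\la f_\sigma f_{\sigma'}\ra=\delta_{\sigma\sigma'}$.
\item We have $\la|f_\sigma|^2\ra\to1$ as $\Im\tau\to\infty$.
\item The integral of $f_\sigma\omega_\tau$ along a closed path, or along a path between two zeros, is a solution of $\ddot y+p_\sigma y=0$.
\item The functions $p_\sigma$ are pairwise distinct, and $p_{\id}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{(i)} The $\omega_\sigma$ are a basis of the holomorphic forms. The form $\eta_\sigma=f_\sigma\omega_\tau$ has class $(\phi'_\sigma)^{-1/2}(\alpha_\sigma+\phi_\sigma\beta_\sigma)$. Its derivative $\dot\eta_\sigma=\dot f_\sigma\omega_\tau+f_\sigma\,db$ is closed and square integrable, has continuous local primitives, and represents the derivative of this class. Hence
\[
\la f_{\sigma'}f_\sigma\ra=\int_X\eta_{\sigma'}\wedge\dot\eta_\sigma=[\eta_{\sigma'}]\cup[\dot\eta_\sigma]=\delta_{\sigma\sigma'} .
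\]

\textbf{(ii)} Computing $\int\eta_\sigma\wedge\overline{\eta}_\sigma$ in the same way gives $\la|f_\sigma|^2\ra=\Im\phi_\sigma/(|\phi'_\sigma|\Im\tau)$. Now use \eqref{eq:cusp}.

\textbf{(iii)} The absolute periods are constant combinations of $(\phi'_\sigma)^{-1/2}$ and $\phi_\sigma(\phi'_\sigma)^{-1/2}$, and these two functions solve the equation. By Theorem~\ref{thm:moller}(ii), a path between zeros has the same periods as some rational cycle. There are only countably many rational cycles, so by analyticity one of them works for all $\tau$.

\textbf{(iv)} If $p_\sigma=p_{\sigma'}$, then $\phi_\sigma$ and $\phi_{\sigma'}$ differ by a M\"obius transformation. Equivariance then gives $\sigma(\tr A^2)=\sigma'(\tr A^2)$ for all $A\in\SL(X,\omega)$. The trace of any hyperbolic element generates $K$ \cite{KS}, so $\sigma=\sigma'$.
\end{proof}

\begin{remark}\label{rem:minusI}
An affine automorphism with derivative $-I$ acts by $-1$ on each $W_\sigma$, hence on $H^1(X;\R)$, so it is a hyperelliptic involution. Conversely, a hyperelliptic involution sends $\omega$ to $-\omega$, so it is affine with derivative $-I$.
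\end{remark}

\subsection{Poles and Lyapunov exponents}\label{subsec:exponents}
Choose a Veech fibration $\pi:\widetilde{\mathbb X}\to\overline B$ on which every zero of $\omega$ defines a section, and let $\omega_\pi$ be its relative dualizing sheaf. We use the following standard facts.
\begin{itemize}
\item The eigenforms give a splitting $\pi_*\omega_\pi=\bigoplus_\sigma\Lb_\sigma$ into line bundles \cite{Mol06a}.
\item The numbers $\lambda_\sigma=\deg\Lb_\sigma/\deg\Lb_{\id}$ are the $g$ nonnegative Lyapunov exponents of the Teichm\"uller curve \cite{BM}.
\item The section $S$ given by a zero of order $m$ satisfies $\omega_\pi\cdot S=-S^2=\deg\Lb_{\id}/(m+1)$ \cite{CM}.
\end{itemize}

\begin{lemma}\label{lem:weight}
For every $\sigma$, we have $\epsilon_\sigma\le1-\lambda_\sigma$.
\end{lemma}

\begin{proof}
The inclusion of $\Lb_\sigma$ is a section of $\omega_\pi\otimes\pi^*\Lb_\sigma^{-1}$. Suppose that it vanishes to order exactly $k$ along $S$. Then $\omega_\pi(-kS)\otimes\pi^*\Lb_\sigma^{-1}$ has nonnegative degree on $S$, which says that $\lambda_\sigma\le(k+1)/(m+1)$. So the order $m-k$ of the pole of $f_\sigma$ along $S$ is at most $(1-\lambda_\sigma)(m+1)$.
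\end{proof}

\section{The conservation law}\label{sec:conservation}

In \S\ref{subsec:aux} we attach two auxiliary functions to each eigenfunction. In \S\ref{subsec:moments} we use them to prove Theorem~\ref{thm:conservation} and Pearson's equation, and in \S\ref{subsec:products} we draw two consequences. Nothing in this section requires $X$ to be hyperelliptic.

\subsection{Two auxiliary functions}\label{subsec:aux}
Fix $\sigma$, and write $f,p,\epsilon$ for $f_\sigma,p_\sigma,\epsilon_\sigma$.

\begin{lemma}\label{lem:H}
There is a unique continuous function $H=H_\sigma$ on $X\times U$, vanishing on $\Sigma$ and smooth away from it, such that
\begin{equation}\label{eq:H}
H_a=\ddot f+pf\qquad\text{and}\qquad\db H=2\dot f .
\end{equation}
Near each zero we have $H=O(|z|^{1-\epsilon})$ and $dH=O(|z|^{-\epsilon})$. Near a zero where $f$ has no pole we have $H=O(|z|)$.
\end{lemma}

\begin{proof}
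Let $F$ be the multivalued primitive of $f\omega_\tau$ based at a zero, and set
\[
H=\ddot F+pF .
\]
Two branches of $F$ differ by a period, so $H$ is single-valued by Lemma~\ref{lem:eigen}(iii). From $F_a=f$ and $F_b=\tau f$ we get $H_a=\ddot f+pf$ and $H_b=\tau H_a+2\dot f$. This gives \eqref{eq:H}, uniqueness, and the bound on $dH$.

Near a zero $P$, we have $F=F(P)+O(|z|^{1-\epsilon})$, with error $O(|z|)$ if $f$ has no pole at $P$. The function $F(P)$ of $\tau$ is killed by $\partial_\tau^2+p$, again by Lemma~\ref{lem:eigen}(iii). The bounds on $H$ now follow from Cauchy's estimates in $\tau$.
\end{proof}

\begin{lemma}\label{lem:Delta}
The function
\[
\Delta=\Delta_\sigma=\dot f^{\,2}-f_aH
\]
is meromorphic on each $X_\tau$ and has weight at most $2\epsilon$. If $P$ is a point where $f$ has no pole and $H$ vanishes, then $\Delta$ is regular at $P$ and $\Delta(P)=\dot f(P)^2$.
\end{lemma}

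\begin{proof}
By \eqref{eq:dbar} and \eqref{eq:H}, we have $\db\Delta=2\dot ff_a-2f_a\dot f=0$ away from $\Sigma$. Both terms of $\Delta$ are $O(|z|^{-2\epsilon})$ near $\Sigma$. The last claim is clear if $P\notin\Sigma$. If $P\in\Sigma$, then $f_a=o(|z|^{-1})$ and $H=O(|z|)$, so $f_aH\to0$ at $P$.
\end{proof}

\subsection{Moments}\label{subsec:moments}
The next proposition contains Theorem~\ref{thm:conservation}, by Lemma~\ref{lem:weight}.

\begin{proposition}\label{prop:conservation}
If $\sum_i\epsilon_{\sigma_i}<2$, then $\la f_{\sigma_1}\cdots f_{\sigma_k}\ra$ is independent of $\tau$.
\end{proposition}

\begin{proof}
Let $h$ be a function of weight $w<2-\epsilon_\sigma$. Then $hH_\sigma=O(|z|^{-s})$ with $s=w+\epsilon_\sigma-1<1$, so \eqref{eq:stokes} applies to it. Since $\db(hH_\sigma)=2h\dot f_\sigma$, we get
\begin{equation}\label{eq:orth}
\la h\dot f_\sigma\ra=0 .
\end{equation}
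By the product rule, the derivative of $\la f_{\sigma_1}\cdots f_{\sigma_k}\ra$ is a sum of terms of this form.
\end{proof}

\begin{proposition}[Pearson's equation]\label{prop:pearson}
Let $Q$ be a polynomial with constant coefficients such that $(\deg Q+1)\epsilon<2$. Then
\[
\la\Delta\,Q'(f)\ra=p\,\la f\,Q(f)\ra .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:orth}, we have $\la Q(f)\dot f\ra=0$ for all $\tau$. Differentiating gives
\[
\la Q'(f)\dot f^{\,2}\ra+\la Q(f)\ddot f\ra=0 .
\]
On the other hand, $\la\partial_a(Q(f)H)\ra=0$ by \eqref{eq:stokes}. By \eqref{eq:H}, this reads
\[
\la Q'(f)f_aH\ra+\la Q(f)\ddot f\ra+p\la fQ(f)\ra=0 .
\]
Subtract the second equation from the first.
\end{proof}

\subsection{Products of eigenfunctions}\label{subsec:products}
\begin{lemma}\label{lem:products}
If $\epsilon_\sigma+\epsilon_{\sigma'}<1$, then $f_\sigma f_{\sigma'}$ is a linear combination of eigenfunctions with coefficients independent of $\tau$.
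\end{lemma}

\begin{proof}
The product has weight less than $1$. By Lemma~\ref{lem:eigen}(i), it is a combination of eigenfunctions in which $f_{\sigma''}$ has coefficient $\la f_\sigma f_{\sigma'}f_{\sigma''}\ra$. This is constant by Proposition~\ref{prop:conservation}.
\end{proof}

\begin{lemma}\label{lem:real}
If $\epsilon_\sigma<1/2$, then the constant $\la f_\sigma^3\ra$ is real.
\end{lemma}

\begin{proof}
Write $f=f_\sigma$, and let $\Im\tau\to\infty$. By Lemma~\ref{lem:eigen}(i) and (ii),
\[
\la(\Im f)^2\ra=\tfrac12\bigl(\la|f|^2\ra-\Re\la f^2\ra\bigr)\longrightarrow0 .
\]
By Lemmas~\ref{lem:products} and \ref{lem:eigen}(ii), the function $f^2$ stays bounded in $L^2$. Since $|\Im f^3|\le3|f|^2|\Im f|$, the Cauchy--Schwarz inequality shows that $\Im\la f^3\ra\to0$.
\end{proof}

\section{The quotient sphere}\label{sec:sphere}

From now on, $(X,\omega)$ satisfies the hypotheses of Theorem~\ref{thm:main}. We describe the quotient sphere in \S\ref{subsec:marked} and find the nonconstant eigenfunctions of least weight in \S\ref{subsec:least}. In \S\ref{subsec:unique} we show that there is only one of them.

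\subsection{Marked points}\label{subsec:marked}
The hyperelliptic involution $\iota$ is affine with derivative $-I$, so it is a hyperelliptic involution of every $X_\tau$. The \emph{marked points} of the sphere $X_\tau/\iota$ are the images of the Weierstrass points and of the zeros of $\omega$. Near a marked point, with local coordinate $\xi$, the form $\omega_\tau$ is a unit times $\xi^\mu d\xi$. The \emph{exponent} $\mu$ is
\begin{itemize}
\item $-1/2$ for a Weierstrass point that is not a zero, which we call \emph{regular};
\item $(m-1)/2$ for a Weierstrass point that is a zero of (necessarily even) order $m$;
\item $m$ for a pair of zeros of order $m$ exchanged by $\iota$.
\end{itemize}
No exponent is $0$, and the exponents sum to $-2$. A pole of order $k$ of a rational function, at a marked point with $\mu>0$, has weight $k/(\mu+1)$.

The hypothesis of Theorem~\ref{thm:main} says exactly that the largest exponent $\mu_{\max}$ is at least $3/2$. Let $P_1,\dots,P_r$ be the marked points with this exponent; we call them the \emph{top points}. Put
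\[
\epsilon=\frac1{\mu_{\max}+1}\le\frac25 .
\]
Since the exponents sum to $-2$,
\begin{equation}\label{eq:count}
\text{there are at least $4+3r$ regular Weierstrass points.}
\end{equation}

We record two observations. First, the marked sphere determines $(X_\tau,\omega_\tau)$ up to scale, while some ratio of periods of $\omega_\tau$ is a nonconstant function of $\tau$. Hence
\begin{equation}\label{eq:moves}
\text{the marked points do not all move by a family of M\"obius maps.}
\end{equation}

Second, each $f_\sigma$ is $\iota$-invariant, while $\iota$ reverses $\partial_a$ and $\partial_b$. By uniqueness in Lemma~\ref{lem:H}, we have $H_\sigma\circ\iota=-H_\sigma$. So $H_\sigma$ vanishes over every marked point, and $\Delta_\sigma$ descends to a rational function on the sphere.

\subsection{Eigenfunctions of least weight}\label{subsec:least}
\begin{proposition}\label{prop:least}
There are $r$ eigenfunctions $f_1,\dots,f_r$ of weight $\epsilon$ such that, for every $\tau\in U$, the functions $1,f_1,\dots,f_r$ form a basis of the rational functions with at most simple poles at $P_1,\dots,P_r$ and no other poles.
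\end{proposition}

\begin{proof}
By partial fractions, the functions of weight less than $1$ have a basis consisting of the constant $1$ and, for each marked point and each integer $1\le k<\mu+1$, a function whose only pole is one of order $k$ at that point. List the weights of these functions as $0=w_1\le\dots\le w_g$. For $w<1$, the functions of weight at most $w$ form a space of dimension $\#\{i:w_i\le w\}$. Since the eigenfunctions are linearly independent, the $i$th smallest of the $\epsilon_\sigma$ is at least $w_i$.

For each exponent $\mu$, including $\mu=-1/2$, we have
\[
\sum_{1\le k<\mu+1}\Bigl(1-\frac k{\mu+1}\Bigr)=
\begin{cases}\dfrac\mu2&\text{if }\mu\in\Z,\\[2mm]
\dfrac\mu2+\dfrac1{8(\mu+1)}&\text{if }\mu\notin\Z.\end{cases}
\]
Summing over the marked points gives
\[
\sum_{i=1}^g(1-w_i)=\sum_{\mu\notin\Z}\frac1{8(\mu+1)} .
\]
By the formula of Eskin--Kontsevich--Zorich for hyperelliptic loci \cite[Corollary~1]{EKZ}, the right side equals $\sum_\sigma\lambda_\sigma$. So Lemma~\ref{lem:weight} gives $\sum\epsilon_\sigma\le\sum w_i$, and the $\epsilon_\sigma$ must be the $w_i$ in some order.

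The least positive $w_i$ is $\epsilon$, and it occurs $r$ times. The functions of weight at most $\epsilon$ are exactly those with at most simple poles at the top points and no other poles.
\end{proof}

We write $p_i,H_i,\Delta_i$ for the objects attached to $f_i$. By Lemma~\ref{lem:Delta}, the rational function $\Delta_i$ has at most double poles at the top points and no other poles. At every other marked point $P$,
\begin{equation}\label{eq:speed}
\Delta_i(P)=\dot f_i(P)^2 .
\end{equation}

\subsection{Uniqueness of the top point}\label{subsec:unique}
\begin{proposition}\label{prop:unique}
We have $r=1$.
\end{proposition}

\begin{proof}
Suppose that $r\ge2$.

\smallskip
\textbf{Step 1: a fixed coordinate.} The map $(1:f_1:\dots:f_r)$ embeds the sphere in $\P^r$ as a rational normal curve, which is cut out by quadrics. Since $2\epsilon<1$, Lemma~\ref{lem:products} applies to all products of two of $1,f_1,\dots,f_r$. The eigenfunctions are linearly independent, so the linear relations among these products do not depend on $\tau$. Hence the image curve does not depend on $\tau$.

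Choose a coordinate $x$ on this curve. Then $f_i=R_i(x)$ for rational functions $R_i$ that do not depend on $\tau$. The top points are the poles of the $R_i$, so they are fixed. We place two of them at $0$ and $\infty$.

\smallskip
\textbf{Step 2: a common factor.} Consider
\[
h=H_i\,\partial_af_j-H_j\,\partial_af_i .
\]
Since $\dot f_i=R_i'\dot x$ and $\partial_af_i=R_i'x_a$, equation \eqref{eq:H} gives
\[
\db h=2(\dot f_i\,\partial_af_j-\dot f_j\,\partial_af_i)=0 .
\]
The function $h$ is $\iota$-invariant. By the estimates used in Lemma~\ref{lem:Delta}, it has at most double poles at the top points and no other poles. So it is a rational function of degree at most $2r$. It vanishes at every regular Weierstrass point, so $h=0$ by \eqref{eq:count}.

Therefore $H_i=R_i'G$ for a function $G$ that does not depend on $i$, defined on a dense open set. Put $D=\dot x^2-x_aG$. Then
\[
\Delta_i=(R_i')^2D ,
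\]
so for each $\tau$ the function $D$ is rational in $x$.

At a point that is not a top point, some $R_i'$ is nonzero, so $D$ is regular there. At a top point, some $R_i$ has a simple pole while $\Delta_i$ has at most a double pole. So $D$ vanishes to order at least two at each finite top point, and $D=O(x^2)$ at $\infty$. We conclude that $D=\kappa(\tau)x^2$, and that $\kappa=0$ if $r\ge3$.

If $r\ge3$, then every $\Delta_i$ vanishes. By \eqref{eq:speed}, all marked points are then fixed in the coordinate $x$, contradicting \eqref{eq:moves}. So $r=2$.

\smallskip
\textbf{Step 3: two top points.} We compute $\partial_aH_i$ from $H_i=R_i'G$ and from \eqref{eq:H}:
\[
R_i''(\dot x^2-D)+R_i'G_a=R_i''\dot x^2+R_i'\ddot x+p_iR_i .
\]
With $\psi=\ddot x-G_a$, this becomes
\begin{equation}\label{eq:ode}
\kappa x^2R_i''+\psi R_i'+p_iR_i=0\qquad(i=1,2).
\end{equation}
Solving for $\psi$ and arguing as we did for $D$, we see that $\psi$ is rational in $x$, regular on $\C^*$, and $O(x)$ at both $0$ and $\infty$. So $\psi=\psi_0(\tau)x$.

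Write $R_i=A_ix+B_ix^{-1}+C_i$. Then \eqref{eq:ode} says that
\[
(\psi_0+p_i)A_i=0,\qquad(2\kappa-\psi_0+p_i)B_i=0,\qquad p_iC_i=0 .
\]
By Lemma~\ref{lem:eigen}(iv), we can choose $\tau$ with $0,p_1,p_2$ distinct. It follows that $C_1=C_2=0$ and $A_1A_2=B_1B_2=0$. Thus one of $f_1,f_2$ is a multiple of $x$, and the other is a multiple of $x^{-1}$. Their product is a nonzero constant, contradicting $\la f_1f_2\ra=0$.
\end{proof}

\section{The motion of the marked points}\label{sec:motion}

By Propositions~\ref{prop:least} and \ref{prop:unique}, the eigenfunction $x=f_1$ is a coordinate on each sphere $X_\tau/\iota$, with the top point at $\infty$. We write $p,H,\Delta$ for $p_1,H_1,\Delta_1$. Let $x_i(\tau)$ be the finite marked points, with exponents $\mu_i$, so that
\[
\omega_\tau=\rho\,dx,\qquad\rho=c(\tau)\prod_i(x-x_i)^{\mu_i}.
\]
We determine $\Delta$ in \S\ref{subsec:Delta0}, derive the equations of motion in \S\ref{subsec:equations}, and solve them in \S\ref{subsec:collisions}. We finish the proof in \S\ref{subsec:proof}.

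\subsection{The polynomial $\Delta$}\label{subsec:Delta0}
\begin{proposition}\label{prop:Delta0}
We have $\Delta=p(\tau)\,\Delta_0(x)$, where $\Delta_0$ is a nonzero polynomial of degree at most two with constant coefficients.
\end{proposition}

\begin{proof}
For each $\tau$, the function $\Delta$ is a polynomial in $x$ of degree at most two. Since $4\epsilon<2$, the moments $m_k=\la x^k\ra$ are constant for $k\le4$. We have $m_0=m_2=1$ and $m_1=0$. Proposition~\ref{prop:pearson} gives
\begin{equation}\label{eq:system}
\la\Delta\ra=p,\qquad\la\Delta x\ra=\tfrac12m_3\,p,\qquad\la\Delta x^2\ra=\tfrac13m_4\,p .
\end{equation}
This is a linear system for the three coefficients of $\Delta$. Its matrix $(m_{j+k})_{0\le j,k\le2}$ is constant and has determinant $m_4-m_3^2-1$. It suffices to show that this determinant is nonzero.

Suppose that it vanishes. Then $q=x^2-m_3x-1$ satisfies $\la q\ra=\la qx\ra=\la qx^2\ra=0$, so $\la q\Delta\ra=0$. By \eqref{eq:system},
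\[
0=p\bigl(\tfrac13m_4-\tfrac12m_3^2-1\bigr)=-\tfrac16\,p\,(m_3^2+4).
\]
But $p\not\equiv0$ by Lemma~\ref{lem:eigen}(iv), and $m_3$ is real by Lemma~\ref{lem:real}. This is a contradiction.
\end{proof}

\subsection{Equations of motion}\label{subsec:equations}
\begin{lemma}\label{lem:wave}
Define $Z(x,\tau)$ locally by $Z(x,\tau)=a+\tau b$, so that $Z_x=\rho$. Then
\begin{equation}\label{eq:wave}
Z_{\tau\tau}=(\Delta\rho)_x+p\,x\rho ,
\end{equation}
where the subscript $\tau$ denotes the derivative with $x$ held fixed.
\end{lemma}

\begin{proof}
Differentiating $Z(x,\tau)=a+\tau b$ gives $\rho x_a=1$ and $\rho\dot x+Z_\tau=b$. Differentiating the second equation in $a$ and in $\tau$ gives
\[
\rho^2\dot x_a=-\rho_x\dot x-\rho_\tau,\qquad
\rho\ddot x=-\rho_x\dot x^2-2\rho_\tau\dot x-Z_{\tau\tau} .
\]
By the definition of $\Delta$, we have $H=\rho(\dot x^2-\Delta)$. Hence
\[
\rho H_a=\rho_x(\dot x^2-\Delta)+2\rho^2\dot x\,\dot x_a-\rho\Delta_x
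=-\rho_x\dot x^2-2\rho_\tau\dot x-(\Delta\rho)_x .
\]
By \eqref{eq:H}, we also have $\rho H_a=\rho\ddot x+px\rho$. Comparing the two expressions proves the lemma.
\end{proof}

We now expand \eqref{eq:wave} at a marked point. Center $a$ and $b$ at a point of $X$ over $x_i$, so that $Z=\int_{x_i}^x\rho\,dx$. Put $\xi=x-x_i$, and write
\[
\rho=\xi^{\mu_i}\bigl(c_i+O(\xi)\bigr),\qquad c_i=c\prod_{l\ne i}(x_i-x_l)^{\mu_l}.
\]
Differentiating the series for $Z$ term by term gives
\[
Z_{\tau\tau}=\dot x_i^{\,2}\rho_x-(c_i\ddot x_i+2\dot c_i\dot x_i)\,\xi^{\mu_i}+O(\xi^{\mu_i+1}).
\]
Since $\mu_i\ne0$, the coefficients of $\xi^{\mu_i-1}$ and $\xi^{\mu_i}$ in \eqref{eq:wave} yield
\begin{equation}\label{eq:motion}
\dot x_i^{\,2}=p\,\Delta_0(x_i),\qquad
\ddot x_i+2\frac{\dot c_i}{c_i}\,\dot x_i+p\bigl((\mu_i+1)\Delta_0'(x_i)+x_i\bigr)=0 .
\end{equation}

Restrict to a small disk on which $p\ne0$, and choose a parameter $t$ with $\dot t^{\,2}=p$. We write $x_i'=dx_i/dt$, while $\Delta_0'$ still denotes the derivative of the polynomial. Call $x_i$ \emph{stationary} if it is constant, and \emph{moving} otherwise.

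By \eqref{eq:motion}, a stationary point $x_i=e$ satisfies
\begin{equation}\label{eq:stationary}
\Delta_0(e)=0,\qquad(\mu_i+1)\Delta_0'(e)+e=0 .
\end{equation}
So there are at most two stationary points. By \eqref{eq:count}, at least five of the moving points have exponent $-1/2$.

A moving point satisfies
\begin{equation}\label{eq:flow}
(x_i')^2=\Delta_0(x_i),\qquad x_i''=\tfrac12\Delta_0'(x_i).
\end{equation}
The second equation is linear, so $x_i$ extends to an entire function of $t$. Now divide the second equation of \eqref{eq:motion} by $2p\,x_i'$, and use $\ddot x_i=p\,x_i''+\ddot t\,x_i'$. We find that
\begin{equation}\label{eq:E}
E_i(t)=\sum_{l\ne i}\mu_l\,\frac{x_i'-x_l'}{x_i-x_l}+\frac{(2\mu_i+3)\Delta_0'(x_i)+2x_i}{4x_i'}
\end{equation}
equals $-c'/c-\ddot t/(2p)$. Thus \emph{$E_i$ is the same function for all moving points $x_i$}. By analytic continuation, this is an identity of meromorphic functions on $\C$.

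\subsection{Collisions}\label{subsec:collisions}
We say that two moving points \emph{collide} at $t_0\in\C$ if they take the same value there.

\begin{lemma}\label{lem:collide}
Suppose that the moving points $x_i$ and $x_l$ collide at $t_0$. Then $\mu_i=\mu_l$, and this number is the residue at $t_0$ of the common function \eqref{eq:E}. Moreover, every moving point either collides with another one at $t_0$ or has zero velocity at $t_0$.
\end{lemma}

\begin{proof}
Distinct solutions of \eqref{eq:flow} cannot agree in both position and velocity. Hence $x_i'(t_0)=-x_l'(t_0)\ne0$, and no third marked point has the same value at $t_0$. So $E_i$ has residue $\mu_l$ at $t_0$, and $E_l$ has residue $\mu_i$. These are equal and nonzero.

It follows that $E_k$ has a pole at $t_0$ for every moving point $x_k$. So either $x_k'(t_0)=0$, or $x_k$ meets another marked point at $t_0$. If that point is stationary, then $\Delta_0(x_k(t_0))=0$, and again $x_k'(t_0)=0$.
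\end{proof}

\begin{proposition}\label{prop:chebyshev}
After an affine change of the coordinate $x$ that does not depend on $\tau$, there are $n\ge5$ and $j,k\in\{0,1\}$ such that $X_\tau$ is the curve
\begin{equation}\label{eq:cheb}
y^2=(x-2)^j(x+2)^k\bigl(T_n(x)-s\bigr)
\end{equation}
and $\omega_\tau$ is a multiple of $dx/y$. Here $s$ is a nonconstant function of $\tau$.
\end{proposition}

\begin{proof}
There are three cases, according to the shape of $\Delta_0$. Only the last will occur.

\smallskip
\textbf{Case 1: $\Delta_0=L^2$ with $\deg L\le1$.} Each moving point solves $x'=L(x)$ or $x'=-L(x)$, and its velocity never vanishes. Both signs occur, since otherwise all the marked points would move by one affine flow, against \eqref{eq:moves}. Each point of one sign collides, at some time, with each point of the other sign. By Lemma~\ref{lem:collide}, all moving points have the same exponent, and at any collision the two sets of points coincide.

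If $L$ is constant, the two sets move by opposite translations. Each set is then invariant under translation by the difference of any two of its elements. So each has a single element, which is too few.

If $L=\nu(x-e)$, the two sets move by opposite dilations about $e$. In the coordinate $x-e$, each set is invariant under multiplication by the ratio of any two of its elements. So the sets are cosets of the $m$th roots of unity for a single $m$, and $m\ge3$ because there are at least five moving points. The only possible stationary point is $e$. Hence $|\rho|$ is invariant under rotation by $2\pi/m$ about $e$. Since $da\,db$ is a multiple of $|\rho|^2$ times Lebesgue measure in $x$, we get
\[
\la x-e\ra=\la(x-e)^2\ra=0 .
\]
This contradicts $\la x\ra=0$ and $\la x^2\ra=1$.

\smallskip
\textbf{Case 2: $\deg\Delta_0=1$.} In a suitable affine coordinate, the moving points are $(t+\gamma_i)^2$ with the $\gamma_i$ distinct. Two of them collide when $2t=-\gamma_i-\gamma_l$. By Lemma~\ref{lem:collide}, the set of the $\gamma$'s is invariant under the reflection $\gamma\mapsto\gamma_i+\gamma_l-\gamma$ whenever $i\ne l$. As it has at least three elements, it is invariant under a nonzero translation. This is impossible for a finite set.

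\smallskip
\textbf{Case 3: $\Delta_0$ has two distinct roots.} Take an affine coordinate in which the roots are $\pm2$. In it, the moving points are
\[
u_i+u_i^{-1},\qquad u_i=\gamma_i\exp(\nu t),
\]
for a fixed $\nu\ne0$ and distinct $\gamma_i\in\C^*$. Two of them collide when $u_iu_l=1$, and the $i$th has zero velocity when $u_i^2=1$. Every pair collides at some time. By Lemma~\ref{lem:collide}, all moving points have the same exponent, which must be $-1/2$.

The lemma also shows that the set of the $\gamma$'s is invariant under $\gamma\mapsto\gamma_i\gamma_l/\gamma$ whenever $i\ne l$. Composing two such maps, we see that the set is invariant under multiplication by the ratio of any two of its elements. So it is a coset of the $n$th roots of unity, for some $n\ge5$. The moving points are therefore the roots of $T_n-s$, where $s=u_1^n+u_1^{-n}$.

It remains to find the exponent $\mu_e$ of a stationary point $e$, if there is one. We compute in the original coordinate. Choose $t_0$ at which a moving point $x_i$ reaches $e$, so that $u_i=\pm1$. Let $\zeta=\exp(2\pi\sqrt{-1}/n)$. The moving points corresponding to $\zeta u_i$ and $\zeta^{-1}u_i$ collide at $t_0$, so $E_i$ has residue $-1/2$ there.

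We can also read off this residue from \eqref{eq:E}. The function $x_i-e$ has a double zero at $t_0$, and no other marked point equals $e$ at that time. Moreover $x_i'\sim\frac12\Delta_0'(e)(t-t_0)$. So the residue is
\[
2\mu_e+\Bigl(\mu_i+\frac32\Bigr)+\frac e{\Delta_0'(e)}=2\mu_e+1-(\mu_e+1)=\mu_e ,
\]
where we used \eqref{eq:stationary}. Hence $\mu_e=-1/2$.

All the finite marked points thus have exponent $-1/2$, and they are the roots of the right side of \eqref{eq:cheb}.
\end{proof}

\subsection{Regular polygons}\label{subsec:proof}
We can now identify the Teichm\"uller curve.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:chebyshev}. Suppose first that $j=k=1$. We have $n^2(T_n^2-4)=(x^2-4)(T_n')^2$. So the formulas $\xi=T_n(x)$ and $\eta=yT_n'(x)/n$ define a map to the elliptic curve $\eta^2=(\xi^2-4)(\xi-s)$. This map pulls $d\xi/\eta$ back to $n\,dx/y$. Then $(X,\omega)$ covers a torus and has trace field $\mathbb Q$, which is a contradiction.

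So $j+k\le1$. The Teichm\"uller curve lifts to a closed algebraic curve in $\P\Omega\M_g$. This curve contains $(X_s,[dx/y])$, where $X_s$ is the curve \eqref{eq:cheb}, for an open set of values of $s$. Hence it contains these points for all $s\ne\pm2$. Rescale $x$ by $s^{1/n}$ and let $s\to\infty$. The limit
\[
y^2=x^{j+k}(x^n-1),\qquad\omega=dx/y
\]
is smooth of the same genus, so it also lies on the Teichm\"uller curve.

By the Schwarz--Christoffel formula, $\int dx/y$ maps the sector $0<\arg x<\pi/n$ onto a right triangle. The right angle is at the image of $x=1$. The angle at the image of $x=0$ is $\pi/n$ if $j+k=0$, and $\pi/(2n)$ if $j+k=1$. Reflecting in the sides, we see that the limit surface is the double regular $n$-gon in the first case, and the regular $2n$-gon with opposite sides identified in the second.

In the first case $n$ must be odd. Otherwise $(x,y)\mapsto(-x,-y)$ preserves $dx/y$, so the surface covers one of lower genus and is not algebraically primitive. Thus $(X,\omega)$ lies in the orbit of some $(Y_N,\omega_N)$.

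Finally, the trace field of $Y_N$ is $\mathbb Q(\cos(2\pi/N))$. Its genus is $(N-1)/2$ for odd $N$, and $\lfloor N/4\rfloor$ for even $N$. For $g\ge2$, the degree of the trace field equals the genus exactly when $N$ is a prime, twice a prime, or a power of $2$; see \cite{Wright}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:components}]
In $\Omega\M_g(2g-2)^{\hyp}$, the zero has order at least $4$. In $\Omega\M_g(g-1,g-1)^{\hyp}$, the two zeros have order at least $2$ and are exchanged by $\iota$. So Theorem~\ref{thm:main} applies to both components.

The surfaces $Y_N$ of genus $g$ are $Y_{2g+1}$ and $Y_{4g}$, which lie in the first component, and $Y_{4g+2}$, which lies in the second. All of them are Veech surfaces \cite{Veech}. By the criterion above, $Y_{2g+1}$ and $Y_{4g+2}$ are algebraically primitive exactly when $2g+1$ is prime, and $Y_{4g}$ is algebraically primitive exactly when $g$ is a power of $2$.
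\end{proof}

\end{document}
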